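\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathbb O}
\newcommand{\T}{\mathrm T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Sing}{Sing}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
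\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The matrix-valued Allen--Cahn equation beyond singularities]{The matrix-valued Keller--Rubinstein--Sternberg problem beyond singularities of the interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the matrix-valued Allen--Cahn equation converges to mean curvature flow coupled with the two-phase harmonic map flow, through singularities of the interface. The result holds in all dimensions when the interface has Gaussian density below two. This includes all mean convex hypersurfaces and generic surfaces in $\R^3$. Convergence continues until one of the two matrix fields develops a discontinuity. It holds for all time if the fields are initially nearly constant and, for $2\times2$ matrices, for all smooth data without winding. The main step is a H\"older estimate that is uniform in the width and in the curvature of the transition layer.
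\end{abstract}

\maketitle

\section{Introduction}

Let $d,n\ge2$. This paper concerns the limit $\e\to0$ of the equation
\begin{equation}\label{AC}
\pa_tA_\e=\Delta A_\e-\e^{-2}(A_\e A_\e^\T A_\e-A_\e),\qquad A_\e:\R^d\times[0,\infty)\to\R^{n\times n}.
\end{equation}
The expected limit is the two-phase system
\begin{subequations}\label{Sys}
\begin{align}
&\pa_tA_\pm=\Delta A_\pm-\na A_\pm A_\pm^\T\na A_\pm,\quad A_\pm\in\OO_\pm(n)&&\text{in }\Om_\pm(t),\label{Flow}\\
&(A_+,A_-)\in\Lambda&&\text{on }\Ga(t),\label{Pair}\\
&\pa_\nu A_+=\pa_\nu A_-&&\text{on }\Ga(t),\label{Jump}\\
&V\nu=\vec H&&\text{on }\Ga(t).
\end{align}
\end{subequations}
We use the following notation.
\begin{itemize}
\item $\OO_\pm(n)$ are the two components of the orthogonal group, and $\na AA^\T\na A=\sum_i\pa_iAA^\T\pa_iA$.
\item $\Lambda$ is the manifold of \emph{minimal pairs}, those $(P_+,P_-)\in\OO_+(n)\times\OO_-(n)$ for which $P_+^\T P_-$ is a reflection in a hyperplane.
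\item The interface $\Ga(t)$ separates $\Om_+(t)$ from $\Om_-(t)$. It has unit normal $\nu$ pointing into $\Om_-(t)$, normal velocity $V$, and mean curvature vector $\vec H$.
\item Points of space-time are written $X=(x,t)$, with $|X|=\max\{|x|,|t|^{1/2}\}$. We put $Q_r(X)=\overline B_r(x)\times[t-r^2,t]$ and $Q_r=Q_r(0)$. Distances, H\"older norms and Hausdorff dimensions in space-time refer to this metric.
\end{itemize}

\subsection{Background and problem setting}

Rubinstein, Sternberg and Keller \cite{RSK} studied fast reaction and slow diffusion with manifolds of stable equilibria. They predicted an interface moving by mean curvature, with harmonic map flows on its two sides. Lin, Pan and Wang \cite{LPW} treated static minimizers. For \eqref{AC}, Fei, Lin, Wang and Zhang \cite{FLWZ} derived \eqref{Sys} and showed that its smooth solutions are limits of solutions of \eqref{AC}. Other potentials are studied in \cite{DW,Liu}.

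Wang, Wang and Zhang \cite{WWZ} constructed weak solutions of \eqref{Sys} by minimizing movements. They raised the problem of obtaining such solutions from \eqref{AC}, in the manner of Chen and Struwe \cite{CS}. X.~Wang has since done this by a modulated energy method \cite{XW1}, and has proved short-time existence and uniqueness for the limiting system \cite{XW2}.

These dynamical results all stop at the first singular time of the interface, and every closed hypersurface in $\R^d$ has such a time. For the scalar Allen--Cahn equation, Evans, Soner and Souganidis \cite{ESS} and Ilmanen \cite{I93} removed this restriction. They used the comparison principle and a pointwise bound on the discrepancy, and neither is available for general solutions of \eqref{AC}. Laux and Takasao \cite{LT} recently obtained Brakke flows from a system with suitably chosen multi-well potentials. When the wells are manifolds there is a further problem: the fields $A_\pm$ and their coupling conditions must also be carried through the singularities. We do this for \eqref{AC}.

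\subsection{Weak solutions}

For measures $\mu_t$ on $\R^d$, write
\[
\Theta(X,r)=(4\pi r^2)^{-\frac{d-1}2}\int\exp\Big(-\frac{|y-x|^2}{4r^2}\Big)\,d\mu_{t-r^2}(y).
\]
For a Brakke flow of hypersurfaces \cite{Br,I94} this is nondecreasing in $r$, and its limit at $r=0$ is the Gaussian density. A point of the support is \emph{regular} if nearby the flow is smooth with multiplicity one. The other points form the set $\Sing$.

\begin{defn}[Interface flow]
An \emph{interface flow} is an integral Brakke flow with Gaussian densities less than $2$, together with a splitting of the complement of its space-time support $\Ga$ into disjoint relatively open sets $\Om_\pm$. These sets are required to lie on opposite sides of $\Ga$ near each regular point.
\end{defn}

By Lemma \ref{structure}, $\Sing$ has dimension at most $d-2$ in the interior of the time interval.

\begin{defn}[Weak solution]
A \emph{weak solution} of \eqref{Sys} on $[0,T)$ consists of an interface flow and continuous maps $A_\pm:\Om_\pm\cup\Ga\to\OO_\pm(n)$ such that:
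\begin{enumerate}
\item \eqref{Pair} holds at every point of $\Ga$;
\item $1_{\Om_\pm}\na A_\pm\in L^2_{\rm loc}(\R^d\times(0,T))$;
\item for all $\vp\in C_c^\infty(\R^d\times(0,T))$,
\begin{equation}\label{Weak}
\sum_\pm\iint_{\Om_\pm}\big(-A_\pm\pa_t\vp+\na A_\pm\cdot\na\vp+\na A_\pm A_\pm^\T\na A_\pm\,\vp\big)
=\iint V(A_+-A_-)\vp\,d\mu_t\,dt .
\end{equation}
\end{enumerate}
\end{defn}

\begin{rem}
For smooth solutions, \eqref{Weak} is equivalent to \eqref{Flow} and \eqref{Jump}. The test functions need not vanish near $\Sing$. Compared with \cite{WWZ}, we require continuity up to the interface, but not $\pa_tA_\pm\in L^2$ or a bound on the Dirichlet energy at each time.
\end{rem}

\subsection{Main results}

Let $\Ga_0$ be a smooth closed embedded hypersurface, the common boundary of $\Om_+(0)$ and $\Om_-(0)$. We assume:
\begin{itemize}
\item[(D)] every integral Brakke flow with $\mu_0\le\HH^{d-1}\llcorner\Ga_0$ has all Gaussian densities less than $2$.
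\end{itemize}
This condition concerns mean curvature flow alone. It holds if $\Ga_0$ bounds a mean convex domain, if $\Ga_0$ has entropy less than $2$, and for generic $\Ga_0\subset\R^3$. See Lemma \ref{examples}.

Let $A_{0,\pm}:\overline{\Om_\pm(0)}\to\OO_\pm(n)$ be smooth, constant near infinity, and satisfy \eqref{Pair} on $\Ga_0$. Extend them smoothly to a tubular neighborhood of $\Ga_0$ and put $L=\sum_\pm\|\na A_{0,\pm}\|_{C^3}$. We solve \eqref{AC} with the data
\begin{equation}\label{Data}
A_\e(\cdot,0)=\tfrac12(1+\theta_\e)A_{0,+}+\tfrac12(1-\theta_\e)A_{0,-}.
\end{equation}
Here $\theta_\e=\tanh(d_0/(\sqrt2\e))$ near $\Ga_0$, where $d_0$ is the signed distance, positive in $\Om_+(0)$. A fixed cutoff makes $\theta_\e=\pm1$ outside the tubular neighborhood. The energy measures are
\[
\mu^\e_t=c_*\e\Big(\frac12|\na A_\e|^2+\frac1{4\e^2}|I-A_\e^\T A_\e|^2\Big)dx,\qquad c_*=\frac3{2\sqrt2}.
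\]

Our first theorem has no smallness assumption.

\begin{thm}[Convergence and existence, I]\label{main1}
Assume {\rm(D)}. There are $\alpha,\delta_*>0$ with the following property. Every sequence $\e\to0$ has a subsequence for which there are $T^*\in(0,\infty]$ and a weak solution of \eqref{Sys} on $[0,T^*)$, with initial data $\Ga_0$ and $A_{0,\pm}$, such that:
\begin{enumerate}
\item $\mu^\e_t\to\mu_t$ for all $t<T^*$.
\item For each $T<T^*$, the maps $A_\pm$ are $\alpha$-H\"older continuous on $(\Om_\pm\cup\Ga)\cap\{t\le T\}$. For any bounded continuous extensions of them,
\[
A_\e-\tfrac12(1+\det A_\e)A_+-\tfrac12(1-\det A_\e)A_-\to0\quad\text{uniformly on }\R^d\times[0,T].
\]
\item If $T^*<\infty$, then for every $r>0$ there are a sign and points $X,Y\in\Om_\pm\cup\Ga$ with $|X-Y|\le r$ and $|A_\pm(X)-A_\pm(Y)|\ge\delta_*$.
\end{enumerate}
\end{thm}

Thus a singularity of the interface does not by itself end the evolution. The second theorem excludes the discontinuities in (3) for two classes of data.

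\begin{thm}[Convergence and existence, II]\label{main2}
Assume {\rm(D)}. Then $T^*=\infty$ in each of the following cases.
\begin{enumerate}
\item[(a)] $n$ is arbitrary and $\sum_\pm\|A_{0,\pm}-P_\pm\|_{C^4}\le\delta$ for some $(P_+,P_-)\in\Lambda$. Here $\delta>0$ depends only on $\Ga_0$ and $n$.
\item[(b)] $n=2$ and the circle-valued maps $A_{0,\pm}$ have continuous real angles. This is automatic if all components of $\Om_\pm(0)$ are simply connected.
\end{enumerate}
\end{thm}

\begin{rem}
Some restriction on the data is necessary. Let $d=2$, let $\Om_+(0)$ consist of two discs, and let $A_{0,+}=I$. Take $A_{0,-}=I-2m\otimes m$, where the line field $m$ makes opposite half turns around the two discs. On each initial circle, $A_{0,-}$ is a noncontractible loop in $\OO_-(n)$. Once the discs have vanished, that circle bounds a disc in $\Om_-(t)$. Hence $A_-$ cannot remain continuous, and $T^*<\infty$.
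\end{rem}

\subsection{Difficulties, strategies, and novelty}

The estimates in \cite{FLWZ,WWZ,XW1} depend on the curvature of the interface. They cannot simply be replaced by the energy inequality, which bounds $\int|\na A_\e|^2$ only by $C/\e$. A bulk energy of that size could alter the motion of the interface. Our substitute is a H\"older estimate whose only geometric input is the density bound.

\subsubsection{A toy model: the Neumann problem in a singular moving domain}

For $n=2$, the angle $w$ of $A_+$ solves the heat equation in $\Om_+$ with $\pa_\nu w=0$. A H\"older estimate independent of the curvature amounts to a Liouville theorem on ancient flows. One has to exclude that a fast part of the boundary, such as the tip receding from a neckpinch, carries a value of $w$ over a long distance.

Two facts do this. First, the boundary term in the evolution of a Gaussian average of $w$ is the quantity whose square appears in Huisken's monotonicity formula. It is therefore small at all but boundedly many scales. Second, when the density is below two, any two points of $\Om_+$ can be joined backwards in time to a common region of definite size. Harnack's inequality then bridges the remaining scales.

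\subsubsection{\eqref{AC} vs.\ the toy model: difficulties and adaptations}

For \eqref{AC} the interface is unknown, and for $n\ge3$ the phases are coupled nonlinearly. We measure how far $A_\e$ is, on each cylinder, from a segment joining a minimal pair. If this distance decays like a power of the radius, the energy converges to a Brakke flow (Section \ref{S2}). The Liouville theorem of Section \ref{S3} then improves the decay, through a blow-up in which \eqref{Jump} is recovered from conservation laws at an intermediate scale (Section \ref{S4}). A continuity argument closes the loop (Section \ref{S5}).

Several tools are borrowed. The passage to Brakke flows adapts arguments from \cite{Al86,AS,HT,I93,To03}. The doubling of variables comes from \cite{IL}. Proving uniform H\"older bounds by blow-up and a Liouville theorem is familiar from phase segregation \cite{NTTV}. The conservation laws are those behind the weak formulation in \cite{WWZ}.

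\section{Flat solutions and their interfaces}\label{S2}

We write $A=A_\e$ and extend it to $t<0$ by its initial value. Constants, including those implicit in $\ls$, may depend on $d$, $n$, $\Ga_0$ and an upper bound for $L$. The exponent $\alpha\in(0,\frac12)$ is fixed in Proposition \ref{Liouville}; this section is valid for any value.

\subsection{Frames and flatness}

By the maximum principle, $E:=I-A^\T A\ge0$. Parabolic estimates bound $\e^k\na^kA$ for $k\le3$, and $\e^2\pa_tA$. We have
\begin{equation}\label{Eeq}
(\pa_t-\Delta)E+2\e^{-2}(I-E)E=2\na A^\T\na A .
\end{equation}

For $\lambda=(P_+,P_-)\in\Lambda$, let $\Sigma_\lambda$ be the segment from $P_-$ to $P_+$. Left and right multiplication by rotations preserve \eqref{AC} and act transitively on $\Lambda$. To work \emph{in the frame of $\lambda$} means to arrange that $P_\pm=\diag(I_{n-1},\pm1)$. We then write
\[
A=\diag(I_{n-1},a)+Z,\qquad Z=Z^s+Z^0+Z^++Z^-,\qquad h_\pm=\tfrac12(1\pm a).
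\]
Here $Z_{nn}=0$. The matrices $Z^s$ and $Z^0$ are the symmetric and skew parts of the upper left block. The matrices $Z^+$ and $Z^-$ are the skew and symmetric parts of the rest. Thus $|Z|=\dist(A,\Sigma_\lambda)$. Up to errors $O(|Z|^2)$,
\begin{equation}\label{Frame}
\begin{aligned}
\e^2(\pa_t-\Delta)a&=a-a^3,&\qquad\e^2(\pa_t-\Delta)Z^s&=-2Z^s,\\
\e^2(\pa_t-\Delta)Z^0&=0,&\e^2(\pa_t-\Delta)Z^\pm&=(\pm a-a^2)Z^\pm,
\end{aligned}
\end{equation}
and $h_\pm$ satisfies the same equation as $Z^\pm$.

Put $s=\det A$ and $\cS_\pm=\{\pm s\ge-\frac12\}$. The \emph{layer} is $\cL=\cS_+\cap\cS_-$, and $\dd(X)=\dist(X,\cL)$. Let $\pi_\pm$ be the nearest point projection onto $\OO_\pm(n)$. If $Z$ is small, then $\pi_\pm$ is smooth near the values of $A$ on $\cS_\pm$, and
\begin{equation}\label{Proj}
s=a+O(|Z^s|+|Z|^2),\qquad \pi_\pm(A)=P_\pm+Z^0+Z^\pm/h_\pm+O(|Z|^2)\quad\text{on }\cS_\pm .
\end{equation}
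The second formula follows from the symmetry of $\pi_\pm(A)^\T A$. A point $X\in\cL$ determines the pair $\lambda(X)=(\pi_+(A(X)),\pi_-(A(X)))\in\Lambda$. By \eqref{Proj}, $|\lambda(X)-\lambda|\ls\dist(A(X),\Sigma_\lambda)$ for every $\lambda$.

Define
\begin{gather*}
\omega(X,r)=\inf_{\lambda\in\Lambda}\sup_{Q_r(X)}\dist(A,\Sigma_\lambda),\qquad
\osc(X,r)=\max_\pm\operatorname{diam}\pi_\pm\big(A(\cS_\pm\cap Q_r(X))\big),\\
\Phi(X,r)=\osc(X,r)+\omega(X,r)\,1_{\{Q_r(X)\cap\cL\ne\emptyset\}} .
\end{gather*}
Fix a small $\delta_0=\delta_0(d,n)$. We call $A$ \emph{$\vr$-flat} up to time $T$ if
\begin{equation}\label{Flat}
\omega(X,r)\le\delta_0(r/\vr)^{\alpha/2}\qquad\text{for all }t\le T,\ \e\le r\le\vr .
\end{equation}
For $r\le\vr$, the dilation $A(x_0+rx,t_0+r^2t)$ is $(\vr/r)$-flat, with $\e/r$ and $Lr$ in place of $\e$ and $L$. The results of this section concern flat solutions and apply equally to their dilations. They also apply to ancient scalar solutions $\diag(I_{n-1},a)$, for which $\omega=0$.

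\begin{lem}\label{damped}
Let $r\ge\e$, and suppose that $|Z|\le\omega$ on $Q_{2r}(X)$ in some frame, with $\omega$ small. Then on $Q_r(X)$,
\begin{equation}\label{Zbound}
|Z|\ls\sum_\pm\sup_{\cS_\pm\cap Q_{2r}(X)}|\pi_\pm(A)-P_\pm|+\omega^2+\omega e^{-cr/\e}+\sup_{Q_{2r}(X)\cap\{t\le0\}}|Z| .
\end{equation}
If $Q_{2r}(X)\subset\{t>0\}$, then with $g=e^{-c\min\{\dd,r\}/\e}$ we also have
\begin{equation}\label{Damped}
|Z^s|+h_-|Z^+|+h_+|Z^-|\ls\omega^2+\omega g,\qquad h_+h_-\ls\omega^2+g .
\end{equation}
\end{lem}

\begin{proof}
The equation for $Z^s$ is damped at the rate $2\e^{-2}$. Outside $\cS_\pm$ we have $\pm a<-\frac13$, so the equations for $Z^\pm$ and $h_\pm$ are damped there at a rate at least $c\e^{-2}$. Exponential barriers give \eqref{Damped}. On $\cS_\pm$, formula \eqref{Proj} bounds $Z^0$ and $Z^\pm$. Using these bounds as boundary values in the same comparison gives \eqref{Zbound}.
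\end{proof}

\begin{lem}\label{bulk}
Suppose $\e\le r\le\vr$ and $Q_r(X)\cap\cL=\emptyset$. Let $P=\pi(A)$ be the orthogonal polar factor of $A$. Then on $Q_{r/2}(X)$,
\[
r|\na A|\ls1,\qquad|E|+\e|\na E|\ls\e^2/r^2,\qquad r|\na P|\ls\osc(X,r)+Lr .
\]
The last bound also holds for the scale-invariant parabolic $C^{3/2}$ norm of $P-P(X)$. The term $Lr$ is absent if $Q_r(X)\subset\{t>0\}$.
\end{lem}

\begin{proof}
The map $\pi$ is constant on the affine normal spaces of the orthogonal group, and $AE$ is tangent to these spaces. Hence
\begin{equation}\label{Peq}
(\pa_t-\Delta)P=-D^2\pi(A)(\na A,\na A)=O(|\na P||\na A|).
\end{equation}
Also $|\na A|\ls|\na P|+|\na E|$, because $A=P(I-E)^{1/2}$.

For the first bound we may assume that $r/\e$ is large. The damping used in Lemma \ref{damped} shows that $A$ is close to a constant orthogonal matrix on $Q_{3r/4}(X)$. By interpolation, $\e|\na A|$ is small there.

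Suppose that $r|\na A|$ is very large somewhere in $Q_{2r/3}(X)$. Maximize $|\na A|$ times the distance to the parabolic boundary of $Q_{3r/4}(X)$. This gives a point $Y$ such that $\ell=|\na A(Y)|^{-1}$ satisfies $\e\ll\ell\ll r$, and $|\na A|\le2/\ell$ on $Q_\ell(Y)$. By \eqref{Eeq}, $\ell|\na E(Y)|\ls\e/\ell$. By \eqref{Peq} and the small oscillation of $P$, the quantity $\ell|\na P(Y)|$ is small as well. This contradicts the definition of $\ell$.

The other bounds now follow from linear estimates for \eqref{Eeq} and \eqref{Peq}. The argument is valid up to $t=0$, because the data \eqref{Data} satisfy the asserted bounds.
\end{proof}

\subsection{Monotonicity}

Let $\xi=c_*\e(\frac12|\na A|^2-\frac1{4\e^2}|E|^2)$ be the discrepancy. We also write $\mu$ and $\xi$ for the corresponding space-time measures on $\{t\ge0\}$.

\begin{lem}\label{tails}
Let $\e\le r\le\vr/2$, $b\ge\omega(X,2r)$ and $m=\mu(Q_{2r}(X))+\e r^d$. Then
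\[
\iint_{Q_r(X)\cap\{t\ge0\}}\tr E\ls\e m,\qquad\mu(Q_r(X)\cap\{\tr E\le b\})\ls bm,\qquad\xi_+(Q_r(X))\ls(r/\vr)^cm .
\]
\end{lem}

\begin{proof}
The first bound follows by testing the trace of \eqref{Eeq} with a cutoff.

For the second we may take $b$ small. Where $\tr E\le b$, the matrix $A$ is within $Cb$ of an endpoint $P_\pm$ of the optimal segment. The convex function $f(A)=(b^2+|A-P_\pm|^2)^{1/2}$ has $D^2f\ge c/b$ there, and
\[
(\pa_t-\Delta)f(A)+D^2f(\na A,\na A)\le\e^{-2}|E| .
\]
Test with a cutoff and use the first bound. This controls the gradient part of $\mu$. For the potential part use $|E|^2\le b\tr E$.

For the third bound, rescale so that $\e=1$ and work on a cylinder $Q_R$ with $R=(\vr/\e)^{1/2}$. There $\omega\le R^{-\alpha/2}$. With $W(a)=\frac14(1-a^2)^2$, the function $(\pa_t-\Delta)a+W'(a)$ and its gradient are $O(\omega)$. Put
\[
p=\tfrac12|\na a|^2-W(a)-\gamma(2-a^2).
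\]
We have $\na p=\na^2a\,\na a-(W'-2\gamma a)\na a$ and $aW'\le0$. Using the first identity to bound $|\na^2a|$ from below, we obtain
\[
(\pa_t-\Delta)p\le-2\gamma|\na a|^2+C|\na p|/|\na a|+C\omega .
\]
At a positive interior maximum of $p-C(|x|^2+|t|)/R^2$ we have $|\na a|^2\ge2\gamma$. Hence $\gamma^2\ls\omega+R^{-1}\gamma^{-1/2}$. This is impossible for $\gamma=C(\omega+R^{-1})^{2/5}$. For this $\gamma$ we also have $p\le0$ at the initial time. So $p\le0$ at the center.

Since $|\na Z|^2\ls\omega$ by interpolation, we get $\e\xi\ls(\e/\vr)^{3c}$ in the original variables, for some $c>0$. Thus $\xi_+\ls(\e/\vr)^{3c}b^{-2}\mu$ on $\{\tr E\ge b\}$. Take $b=(\e/\vr)^c+\omega(X,2r)$ and use the second bound.
\end{proof}

For an ancient scalar solution the same proof gives $\xi\le0$.

\begin{lem}\label{mono}
Fix $\vr$ and a bound for $\sup_{x,t}\mu_t(B_1(x))$. For $\vr$-flat solutions, $\Theta(X,r)$ is bounded for $\e\le r\le2$, and as $\e\to0$,
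\begin{equation}\label{Mono}
\Theta(X,r)\le\Theta(X,R)+o(1)\qquad(\e\le r\le R\le2)
\end{equation}
uniformly, provided $t-R^2$ and $t-r^2$ lie in $[0,T]$. For small $\e$ the following hold, with $c$ and $K$ depending on the bound for $\Theta$.
\begin{enumerate}
\item If $X\in\cL$ and $\e\le r\le1$, then $\mu_{t-r^2}(B_{Kr}(x))\ge cr^{d-1}$.
\item For $\e\le r\le1$, each time slice of $\{\dd\le r\}$ has volume at most $Kr$ in each unit ball.
\item If $X\in\cS_\pm$ and $K\e\le r\le\vr/K$, then $\cS_\pm\cap Q_{Kr}(X)$ contains a point with time at most $t-r^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho$ be the kernel in $\Theta$ and let $\tau$ be the time remaining to its pole. Ilmanen's identity \cite{I93} holds for systems:
\begin{equation}\label{Huisken}
\frac d{dt}\int\rho\,d\mu_t=-c_*\e\int\rho\,|\pa_tA+\na\log\rho\cdot\na A|^2+\frac1{2\tau}\int\rho\,\xi .
\end{equation}
Let $D$ be the supremum of $\Theta$ over radii in $[\e,2]$. By Lemma \ref{tails}, the last term contributes at most $C(1+D)(r/\vr)^c$ on $r^2\le\tau\le4r^2$. All radii below $\kappa\vr$ together contribute at most $C(1+D)\kappa^c$. Taking $\kappa$ small bounds $D$ in terms of the energy and the initial data.

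Covering by cylinders of radius $\e^{1/4}$ shows that $\xi_+\to0$ uniformly locally in $L^1$. So the radii above $\kappa\vr$ contribute $o(1)$. Since $\kappa$ is arbitrary, \eqref{Mono} follows.

If $X\in\cL$, then $\Theta((x,t+\e^2),\e)\ge c$. Apply \eqref{Mono} and discard the Gaussian tail to get (1). If $t<r^2$, going back to time zero shows that $x$ is within $Cr$ of $\Ga_0$, and (1) again follows. A Vitali covering gives (2).

For (3), move backwards in time from $X$ with $x$ fixed. Either we stay in $\cS_\pm$ for time $r^2$, or we meet $\cL$. In the second case (1) gives mass of order $r^{d-1}$ at an earlier time. There must be a point of $\cL$ near and before that mass, since otherwise Lemma \ref{bulk} would bound it by $C\e r^{d-2}$.
\end{proof}

\subsection{Convergence of the interface}

\begin{prop}\label{Brakke}
Let $A_k$ be $\vr$-flat, with $\e_k\to0$ and uniformly locally bounded energy. Along a subsequence, $\mu^k_t$ converges for every $t$ to an integral Brakke flow. The layers converge locally in Hausdorff distance to its support $\Ga$. The complement of $\Ga$ splits into open sets $\Om_\pm$ on which $s_k\to\pm1$ locally uniformly. These sets lie on opposite sides of $\Ga$ near regular points.
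\end{prop}

\begin{proof}
Put $M_k=c_*\e(\pa_iA:\pa_jA)_{ij}$. We have
\begin{gather*}
\frac d{dt}\int\vp\,d\mu^k_t=-c_*\e\int\big(\vp|\pa_tA|^2+(\na\vp\cdot\na A):\pa_tA\big),\\
\Div(\mu^kI-M_k)=-c_*\e\,\pa_tA:\na A .
\end{gather*}
As in \cite{I93}, the first identity bounds $\iint\e|\pa_tA|^2$ locally and gives a subsequence converging at all times. The statements on $\cL$ and $s_k$ follow from Lemmas \ref{bulk} and \ref{mono}(1). The same lemmas show that $\mu_t$ is carried by a set of locally finite $\HH^{d-1}$ measure. So its upper $(d-1)$-density is positive almost everywhere.

By Fatou's lemma and Lemma \ref{tails}, for almost every $t$ there is a further subsequence with the following local properties at time $t$. The integral $\int\e|\pa_tA|^2$ is bounded, $\xi_+\to0$, and $\limsup_k\mu^k_t(\{\tr E\le b\})\to0$ as $b\to0$. Then $M_k\to M\mu_t$ with $M\ge0$ and $\tr M\le1$. Moreover, $\Div((I-M)\mu_t)$ has a density in $L^2_{\rm loc}(\mu_t)$.

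\emph{Rectifiability.} At almost every $x$, some limit of $r^{1-d}\mu_t(x+r\,\cdot)$ is nonzero. It is invariant under translations in the range of $I-M(x)$, and its mass in $B_R$ is $O(R^{d-1})$. Hence $I-M(x)$ is singular, which forces $M(x)=\nu\otimes\nu$ for a unit vector $\nu$. In particular $\xi\to0$ in $L^1_{\rm loc}$. A varifold with locally bounded first variation and positive upper density is rectifiable \cite{Al72}. So $\mu_t$ is rectifiable, with tangent plane $\nu^\perp$. Brakke's inequality now follows from the two identities by Cauchy--Schwarz and lower semicontinuity, as in \cite{I93}.

\emph{Integrality.} Blow up at a typical point, with tangent plane $\{x_d=0\}$ and multiplicity $\theta$, and take a diagonal sequence. Then $\xi$, $\e|\na'A|^2$ and $\Div(\mu^kI-M_k)$ tend to zero in $L^1_{\rm loc}$. Let $m_k(x')$ be the integral of the energy density in $x_d$ against a cutoff. Then $\na'm_k=\Div'F_k+f_k$, where $F_k,f_k\to0$ in $L^1_{\rm loc}$. The weak $(1,1)$ estimate for singular integrals gives $m_k\to\theta$ locally in measure. This is the constancy argument of \cite{Al86}.

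Choose vertical segments on which $m_k\to\theta$, the integrals of $|\xi|$ and $\e|\na'A|^2$ tend to zero, and the energy near the ends tends to zero. We may also arrange that the energy on $\{|s|\ge1-b\}$ is small when $b$ is small. By the derivative bounds at scale $\e$, both $\e\xi$ and $\e\na'A$ tend to zero uniformly on these segments. Flatness then gives
\[
\e|\pa_ds|=\sqrt{2W(s)}+o(1).
\]
So $s$ is strictly monotone on each component of $\{|s|<1-b\}$, and each component carries energy $1+O(b)+o(1)$. Thus $\theta$ is an integer, namely the number of transitions. At a regular point there is exactly one transition, so the two sides belong to different phases.
\end{proof}

By (D), monotonicity and the compactness of integral Brakke flows \cite{I94}, there are $\sigma,r_*>0$ such that all flows in (D) satisfy $\Theta\le2-2\sigma$ at radii up to $2r_*$. Near $t=0$ this follows from the smoothness of $\Ga_0$. These flows stay in a fixed ball and vanish by a fixed time $T_e$. The local energy identity prevents $\mu^\e_t$ from losing mass at infinity. Proposition \ref{Brakke} and \eqref{Mono} therefore give, for $\vr$-flat solutions with data \eqref{Data},
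\begin{equation}\label{Density}
\Theta(X,r)\le2-\sigma\qquad\text{for }\e\le r\le r_*,\quad\e\le\e_0(\vr).
\end{equation}
The constants $\sigma$ and $r_*$ depend only on $\Ga_0$.

\section{Linear problems}\label{S3}

A \emph{background} of width $\e\ge0$ lives on $\R^d\times(-\infty,0]$ and satisfies $\Theta\le2-\sigma$ at all radii greater than $\e$. There are two kinds.
\begin{itemize}
\item If $\e=0$, it is an interface flow. We put $h=1_{\Om_+}$, $\cL=\Ga$ and $\cD=\Om_+\cup\Ga$. A \emph{mode} is a continuous function $w$ on $\cD$ which is caloric in $\Om_+$ and satisfies $\pa_\nu w=0$ at regular points.
\item If $\e>0$, it is a solution of $\e^2(\pa_t-\Delta)a=a-a^3$ with $|a|\le1$. We put $h=h_+$, $\cL=\{|a|\le\frac12\}$, $\Om_+=\{a>\frac12\}$ and $\cD=\{a\ge-\frac14\}$. A \emph{mode} is a quotient $w=q/h$, where $q$ has polynomial growth and $\e^2(\pa_t-\Delta)q=(a-a^2)q$.
\end{itemize}
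In both cases $h^2\pa_tw=\Div(h^2\na w)$, away from $\Sing$ when $\e=0$. A continuous weak solution of the Neumann problem is smooth up to the regular part of $\Ga$. We set
\[
[w]_\gamma=\sup_{X\ne Y\in\cD}\frac{|w(X)-w(Y)|}{(\e+|X-Y|)^\gamma}.
\]

The class of backgrounds is preserved by dilations, and by moving the origin and discarding later times. By Proposition \ref{Brakke} and Lemma \ref{structure}, backgrounds whose widths tend to zero subconverge to a background of width zero, and the sets $\cL$ and $\cD$ converge. Unless indicated otherwise, constants in this section depend only on $d$ and $\sigma$.

When $\e>0$ we shall use the implication
\begin{equation}\label{Ghost}
w\le\kappa(\e+|X|)\ \text{ on }\cD\quad\Longrightarrow\quad hw\le C\kappa(\e+|X|)\ \text{ everywhere}.
\end{equation}
Indeed, $a-a^2\le-\frac5{16}$ outside $\cD$. So $C\kappa(C\e^2+|x|^2+|t|)^{1/2}$ is a supersolution there, and the maximum principle applies to functions of polynomial growth.

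\subsection{Two ways to pass between scales}

\begin{lem}\label{Harnack}
There is $c_0>0$ such that for every $c>0$ there is $K$ with the following property. Let $\e\le1/K$ and $Y,Y'\in Q_{1/c}$, with $Q_c(Y)\cup Q_c(Y')\subset\Om_+$. Then there are $r\in[2,K/2]$ and $Y''=(y'',-r^2)$ with $|y''|\le r/c_0$ and $Q_{c_0r}(Y'')\subset\Om_+$, such that
\[
\sup_{Q_{c_0r}(Y'')}v\le K\min\{v(Y),v(Y')\}
\]
for every mode $v$ that is nonnegative on $\cD\cap Q_K$.
\end{lem}

\begin{proof}
Otherwise take counterexamples with $K\to\infty$ and pass to a limit. Apply Lemma \ref{ancestor} to points just before the limits of $Y$ and $Y'$. It provides a cylinder of the required size which can be reached from both points by paths in $\Om_+$ running backwards in time. On compact subsets of $\Om_+$ we have $h\to1$, and the potential $\e^{-2}(a-a^2)$ tends to zero exponentially. The parabolic Harnack inequality along these paths gives the estimate with a fixed constant, a contradiction.
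\end{proof}

Let $G=(4\pi|t|)^{-d/2}e^{-|x|^2/(4|t|)}$.

\begin{lem}\label{defect}
For $\e\le1$, the measures $\pa_th$ and $\na h$ are locally uniformly bounded in $\{t<0\}$. For fixed $M\ge2$, as $\e\to0$,
\[
\int_{-M^2}^{-1}\!\int(1+|x|)\,G\,\big|\pa_th+\na h\cdot\na\log G\big|\le C(M)\big(\Theta(0,2M)-\Theta(0,\tfrac12)\big)^{1/2}+o(1).
\]
For $\e=0$ these measures are understood on the regular part of $\Ga$, and there is no error term.
\end{lem}

\begin{proof}
For $\e=0$ the measure in the integral is $|V-\pa_\nu\log G|\,d\mu_t\,dt$. The estimate follows from Huisken's formula and Cauchy--Schwarz.

For $\e>0$, let $u$ be one of $|\pa_ta|$, $|\pa_ia|$ and $|2t\pa_ta+x\cdot\na a|$. Kato's inequality gives
\[
\e^2(\pa_t-\Delta)u+(3a^2-1)u\le2|a-a^3| .
\]
Test with a weight $\vp$ that is Gaussian in space and compactly supported in time. The function $\e^{1/2}u$ is bounded in weighted $L^2$, and $\iint|a-a^3|\vp\ls\e$ by Lemma \ref{tails}. Therefore
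\[
\iint u\vp\le C\iint_{\{|a|\le3/4\}}u\vp+o(1)\le C\Big(\iint\e u^2\vp\Big)^{1/2}+o(1).
\]
The last step uses that $\{|a|\le\frac34\}$ has weighted volume $O(\e)$. Now apply the energy bounds and \eqref{Huisken}, recalling that $\xi\le0$. The factor $1+|x|$ is absorbed in the volume term when Cauchy--Schwarz is applied.
\end{proof}

\subsection{Liouville theorems}

It is essential that the constant in the next lemma does not depend on $\gamma$ or $[w]_\gamma$.

\begin{lem}\label{cone}
Let $w$ be a mode with $[w]_\gamma<\infty$ for some $\gamma\in(0,1)$. Suppose that $0\in\cD$, $w(0)=0$, and $w\le\kappa(\e+|X|)$ on $\cD$, where $\kappa>0$. Then for every $r>C\e$ there is $Y\in Q_{Cr}$ with $Q_{r/C}(Y)\subset\Om_+$ and $w(Y)\ge-C\kappa r$.
\end{lem}

\begin{proof}
Let $c_1\le c_0$ be a small constant, determined below by $d$ and $\sigma$. Say that $\cP(r,H)$ holds if there is $Y=(y,-r^2)$ with
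\[
|y|\le r/c_1,\qquad Q_{c_1r}(Y)\subset\Om_+,\qquad w(Y)\ge-H .
\]
A point with the first two properties exists whenever $r/\e$ is large. This follows by compactness, since a background of width zero with $\cD\ne\emptyset$ has points of $\Om_+$ at time $-1$ if $0\in\cD$.

\emph{Step 1: one iteration.} Fix $M\ge2$. Suppose that $\cP(r,H)$ holds, with $H\ge0$ and $r>K(M)\e$. Apply Lemma \ref{Harnack} at scale $r$ to $\kappa(\e+Kr)-w$. We obtain $r'\in[2r,Kr]$ and a cylinder of radius $c_0r'$ on which $w\ge-H'$, where $H'=KH+C\kappa r$. In particular $\cP(r',H')$ holds.

Call the step \emph{good} if $\Theta(0,2Mr')-\Theta(0,r'/2)\le\eta(M)$, with $\eta(M)$ small. We claim that $\cP(Mr',H'')$ then holds, where $H''=2H'+\kappa Mr'$. The function $z=(1+w/H'')_+$ is a subsolution. By \eqref{Ghost}, $hz\ls1+|x|/(Mr')$ for $|t|\le(Mr')^2$. Put $J(t)=\int h^2zG\,dx$. Then
\[
J'(t)\le\int zG\,\big(\pa_th^2+\na h^2\cdot\na\log G\big)
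\]
in the sense of distributions. For $\e=0$, this is justified across $\Sing$ by the cutoffs \eqref{Cutoff}.

Since $z\ge\frac12$ on the cylinder just found, $J(-r'^2)\ge2c_2$, where $c_2>0$ depends only on $c_0$ and $d$. Lemma \ref{defect} gives $J(-(Mr')^2)\ge c_2$, if $\eta(M)$ is small and $K(M)$ is large.

Three regions contribute little to this last integral. The first is $\{|x|>Mr'/c_1\}$. The second is $\{\dd\le c_1Mr'\}$, by Lemma \ref{mono}(2), which also holds for $\e=0$. The third is the rest of the minus phase, where $h$ is exponentially small. For suitable $c_1$ their total contribution is less than $c_2$. So $z>0$ at some remaining point, which proves the claim. The choice of $c_1$ did not involve $K$.

\emph{Step 2: many iterations.} Starting from $\cP(r_0,H_0)$, we obtain $\cP(r_j,H_j)$ with
\[
2r_j\le r_{j+1}\le KMr_j,\qquad H_{j+1}\le K_0H_j+C\kappa r_{j+1},
\]
where $K_0=2K$. Good steps have $r_{j+1}\ge Mr_j$. Since $\Theta(0,\cdot)$ is monotone and bounded, at most $C(M)$ steps are not good. Put $\vartheta=\log K_0/\log M$. If $\vartheta\le\frac12$, summation gives
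\begin{equation}\label{Recursion}
H_j\le C(M)\big((r_j/r_0)^\vartheta H_0+\kappa r_j\big).
\end{equation}

\emph{Step 3: starting the iteration.} Let $\e=0$. First choose $M$ so large that $\vartheta<\gamma$. We may take $H_0=C[w]_\gamma r_0^\gamma$. Letting $r_0\to0$ in \eqref{Recursion}, we find that $\cP(r,C(\gamma)\kappa r)$ holds for a sequence of radii tending to zero. Now restart from these radii with $M=K_0^2$. The first term in \eqref{Recursion} is at most $C(\gamma)\kappa(r_0r_j)^{1/2}$, which tends to zero with $r_0$. The second term has a constant independent of $\gamma$. Stop at the first $r_j\ge r$.

Let $\e>0$, and take $M=K_0^2$ and $r_0=2K(M)\e$. By compactness and the strong maximum principle, $h\ge c(R)$ on $Q_{R\e}$. So \eqref{Ghost} shows that $C(R)\kappa\e-w\ge0$ there. Harnack's inequality at scale $\e$ gives $\cP(r_0,C\kappa\e)$, and \eqref{Recursion} applies.
\end{proof}

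From now on $\beta=\frac9{10}$.

\begin{prop}\label{Liouville}
There is $\alpha=\alpha(d,\sigma)\in(0,\frac12)$ such that a mode $w$ is constant in each of the following cases:
\begin{enumerate}
\item $[w]_\alpha<\infty$;
\item $[w]_\beta<\infty$ and the background satisfies $\Theta\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{Ghost}, it suffices to show that $w$ is constant on $\cD$.

(1) Suppose $[w]_\alpha=1$. After rescaling, there are $X_1,Y_1\in\cD$ with $\e+|X_1-Y_1|=1$ and $w(X_1)-w(Y_1)\ge1-\alpha/4$. Let $(X,Y)$ maximize
\[
w(X)-w(Y)-(\e+|X-Y|)^\alpha-\alpha|X-X_1|-\alpha|Y-Y_1|
\]
on $\cD\times\cD$. Then $|X-X_1|+|Y-Y_1|\le\frac14$ and $w(X)-w(Y)\ge\frac12$. Concavity of the power gives, on $\cD$,
\[
w(Y)-3\alpha|\cdot-Y|\le w\le w(X)+3\alpha|\cdot-X| .
\]
Apply Lemma \ref{cone} at a large fixed scale to $w-w(X)$ at $X$, and to $w(Y)-w$ at $Y$. We get points well inside $\Om_+$ at which $w\ge w(X)-C\alpha$ and $w\le w(Y)+C\alpha$, respectively. Next apply Lemma \ref{Harnack}, with these two points, to $w(X)+C\alpha-w$ and to $w-w(Y)+C\alpha$. This yields one point $Y''$ with
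\[
w(X)-C\alpha\le w(Y'')\le w(Y)+C\alpha .
\]
The constants do not depend on $\alpha$. For small $\alpha$ this is a contradiction.

(2) If $\e=0$, equality holds in Huisken's formula about every point of $\Ga$. So $\Ga$ is empty or a static hyperplane, and the claim follows by even reflection.

Let $\e=1$, and let $m(r)$ be the supremum of the oscillations of $w$ on the sets $\cD\cap Q_r(X)$. By (1) we may assume that $m(r)/r^\alpha$ is unbounded on $[1,\infty)$. Fix $\beta'\in(\beta,1)$. Take $R_k\to\infty$ at which $m(r)/r^\alpha$ is at least half its supremum over $[1,R_k]$. Then take $r_k$ almost maximizing $m(r)/r^{\beta'}$ on $[R_k,\infty)$. It follows that
\[
m(r)\le Cm(r_k)\max\{(r/r_k)^\alpha,(r/r_k)^{\beta'}\}\qquad(r\ge1).
\]
Dilate by $r_k$ about an almost extremal cylinder, subtract a constant from $w$, and divide by $m(r_k)$. On $\cD$ these functions subconverge to a nonconstant continuous $w_\infty$ of sublinear growth. Extend $w_\infty$ continuously.

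We have $q_k-h_kw_\infty\to0$ locally uniformly. Within distance $R\e_k$ of $\cD$ this follows from \eqref{Ghost}. Beyond that distance both $q_k$ and $h_k$ are $O(e^{-cR})$, by damping. The bounds in Lemma \ref{defect} now allow us to pass to the limit in
\[
\iint q_k\big(2\vp\,\pa_th_k+h_k\pa_t\vp+2\na h_k\cdot\na\vp+h_k\Delta\vp\big)=0 .
\]
So $w_\infty$ is a mode on a background of width zero with $\Theta\le1$. By reflection it is constant, a contradiction.
\end{proof}

\section{Uniform estimates}\label{S4}

\subsection{The transmission condition}

\begin{lem}\label{trans}
Let $1$-flat solutions $A_k$, with $\e_k\to0$, converge to an interface flow as in Proposition \ref{Brakke}. Suppose that $\Phi_k(X,r)\le N_kr^\beta$ for $r\ge\e_k$ on a neighborhood $U$ of a regular point after the initial time.
\begin{enumerate}
\item If $N_k$ is constant and $\pi_\pm(A_k)\to A_\pm$ uniformly on $\cS_\pm$, then $|\na A_\pm|\ls\dist(\cdot,\Ga)^{\beta-1}$ locally in $U$, and \eqref{Weak} holds for $\vp\in C_c^\infty(U\setminus\Sing)$.
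\item If $N_k\to0$ and $(\pi_\pm(A_k)-P_\pm)/N_k\to Y_\pm$ uniformly on $\cS_\pm$ in a fixed frame, then $Y_\pm$ satisfy the same identity without the quadratic term.
\end{enumerate}
\end{lem}

\begin{proof}
Drop $k$, and put $\ell=\e^{4/5}$ and $\omega=N\ell^\beta$. Choose a maximal $\ell$-separated set $\{X_i\}_{i\ge1}$ in $\cL$. Choose a partition of unity $\{\vp_i\}_{i\ge0}$ at the parabolic scale $\ell$, such that $\vp_0=0$ on $\{\dd\le\ell\}$ and $\vp_i$ is supported within $4\ell$ of $X_i$. By Lemma \ref{mono}(2), the supports with $i\ge1$ have total volume $O(\ell)$. Near $X_i$ we use the frame of $\lambda(X_i)$. In it,
\[
|Z|+\e|\na Z|+\e^2|\pa_tZ|\ls\omega .
\]

\emph{Step 1: conservation laws.} The one-forms $J^1=\frac12(A^\T dA-dA^\T A)$ and $J^2=\frac12(dA\,A^\T-A\,dA^\T)$ satisfy $J(\pa_t)=\Div J(\na)$. Up to errors $O(|Z||dZ|)$, the upper block of $J^1$ is $dZ^0$, and for $j<n$,
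\[
\tfrac12(J^1\pm J^2)_{jn}=(h_\pm dZ^\pm-Z^\pm dh_\pm)_{jn}.
\]
So a linear combination of their entries, with constant coefficients depending smoothly on $\lambda(X_i)$, is a matrix-valued form
\[
K_i=dZ^0+\sum_\pm(h_\pm dZ^\pm-Z^\pm dh_\pm)+O(|Z||dZ|)
\]
which satisfies $K_i(\pa_t)=\Div K_i(\na)$ exactly. We rotate it back to the original coordinates. Test this law with $\vp\vp_i$, test \eqref{Peq} with $\vp\vp_0$, and add.

\emph{Step 2: spatial terms.} We have $|J^1(\na)|+|J^2(\na)|\ls\omega/\e$, and neighboring pairs $\lambda(X_i)$ differ by $O(\omega)$. Hence $K_i(\na)-K_j(\na)=O(\omega^2/\e)$ on overlaps. Where $\vp_0\vp_i\ne0$, formulas \eqref{Proj} and \eqref{Damped}, with estimates at scale $\e$, give $K_i(\na)-\na P=O(\omega^2/\e+\omega\e^{10})$. Since $\sum_{i\ge0}\na\vp_i=0$, the spatial terms equal
\begin{equation}\label{Space}
\iint\vp_0\big(\na P\cdot\na\vp+\vp\,D^2\pi(\na A,\na A)\big)+O(\omega^2/\e+\omega\ell/\e).
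\end{equation}
The error is $o(N)$.

By Lemma \ref{bulk}, $|\na P|\ls N\dd^{\beta-1}$. So $\vp_0|\na P|^2/N^2$ is equi-integrable. Replacing $D^2\pi(\na A,\na A)$ by $\na PP^\T\na P$ costs at most
\[
C\iint_{\{\dd\ge\ell\}}\big(|\na P||\na E|+|E||\na P|^2\big)\ls N\e\ell^{\beta-2}=N\e^{3/25}.
\]

\emph{Step 3: time derivatives.} Write $\lambda(X_i)=(P^i_+,P^i_-)$, $D_i=\frac12(P^i_+-P^i_-)$ and $D=\sum_{i\ge1}\vp_iD_i$. Then
\[
K_i(\pa_t)=\pa_tA-D_i\pa_ts-\pa_tB_i+O(\omega|\pa_tA|+\omega^2/\e^2),
\]
where $B_i=Z^s+h_-Z^++h_+Z^-+(a-s)D_i$. By \eqref{Proj} and \eqref{Damped}, $|B_i|\ls\omega^2+\omega e^{-c\dd/\e}$. Integrate the term $\pa_tB_i$ by parts, and use $\iint\e|\pa_tA|^2\ls1$. The term $\pa_tB_i$ and the errors contribute at most a constant times
\[
\omega^2/\ell+\omega\e/\ell^2+\omega(\ell/\e)^{1/2}+\omega^2\ell/\e^2\ls N\e^{3/25}.
\]

In case (1) let $\Pi$ be the identity. In case (2) let $\Pi$ erase the $(n,n)$ entry in the fixed frame. In both cases $|\Pi D_i|\ls N$. Put $\tilde A=\vp_0P+(1-\vp_0)A$ and $f(s)=\frac12(3s-s^3)$.

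Where $0<\vp_0<1$, both $|\Pi(A-P)|$ and $N|s-f(s)|$ are $O(\omega^2+N\e^{10})$. Where $\vp_0=0$, we have $|\pa_tD|\ls\omega/\ell^2$. Also $\iint|s-f(s)|\ls\e$ by Lemma \ref{tails}. After applying $\Pi$, the terms with time derivatives therefore equal
\begin{equation}\label{Time}
-\Pi\iint\big(\tilde A\,\pa_t\vp+\vp D\,\pa_tf(s)\big)+o(N).
\end{equation}

Finally, $|\pa_tf(s)|\ls|E||\pa_tA|$ is bounded in $L^1$. Its integral over $\{\dd\ge\ell\}$ tends to zero, since $|E|\ls\e^2/\dd^2$ there. Its weak limit is $2V\,d\mu_t\,dt$. Away from $\Ga$, the gradients $\na P/N$ converge locally uniformly, by Lemma \ref{bulk}. Divide \eqref{Space} and \eqref{Time} by $N$ and pass to the limit.
\end{proof}

\subsection{The blow-up argument}

\begin{lem}\label{blowup}
Let $R_k\to\infty$ and $N_k\to0$. Let $A_k$ be dilated solutions, $R_k$-flat up to time $0$, with $\e_k\le1$ and $\Theta\le2-\sigma$ at radii in $[\e_k,R_k]$. Assume that
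\[
\Phi_k(X,r)\le N_kr^\gamma\qquad\text{for }X\in Q_{R_k},\ \e_k\le r\le R_k .
\]
If the initial times stay bounded, assume that $L_k=o(N_k)$ and that the dilation radii tend to zero. Suppose that one of the following holds:
\begin{enumerate}
\item $\gamma=\beta$, and $\Theta(X,r)\le1+o(1)$ for these $X$ and $r$;
\item $\gamma=\alpha$, and along any subsequence with $\e_k\to0$ we have $\Phi_k(X,r)\ls N_kr^\beta$ near each regular point of the limit after the initial time.
\end{enumerate}
Then $\Phi_k(0,1)=o(N_k)$.
\end{lem}

\begin{proof}
We pass to subsequences freely. If the layers leave every compact set, Lemma \ref{bulk} gives $\Phi_k(0,1)\ls N_kR^{\gamma-1}+o(N_k)$ for every $R$, and we are done.

Otherwise take a bounded sequence $X_k\in\cL$ and use the frame of $\lambda(X_k)$. Then $|Z|\ls N_k(1+|X|)^\gamma$ on expanding cylinders. We claim that
\begin{equation}\label{Claim}
\pi_\pm(A_k)-P_\pm=o(N_k)\qquad\text{locally uniformly on }\cS_\pm .
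\end{equation}
Suppose first that the initial times tend to $-\infty$.

If $\e_k\to\e>0$, then $a_k$ converges to a background. The quotient $Z/N_k$ converges to a solution of the linear equations in \eqref{Frame}, which we again call $Z$. The component $Z^0$ is caloric with sublinear growth, so it is constant. By \eqref{Proj}, the entries of $Z^+/h_+$ are modes with finite seminorm $[\,\cdot\,]_\gamma$. The same holds for $Z^-/h_-$ after exchanging the phases. Proposition \ref{Liouville} shows that they are constant.

If $\e_k\to0$, the interfaces converge to a background of width zero. By Arzel\`a--Ascoli, $(\pi_\pm(A_k)-P_\pm)/N_k$ converge to H\"older maps $Y_\pm$ on $\Om_\pm\cup\Ga$. They are tangent to $\OO_\pm(n)$ at $P_\pm$. In the notation used for $Z$, this means
\[
Y_+=Y^0_++Y^+,\qquad Y_-=Y^0_-+Y^- .
\]
On $\Ga$ the pair $(Y_+,Y_-)$ is tangent to $\Lambda$, which means $Y^0_+=Y^0_-$. Both maps are caloric off $\Ga$, by \eqref{Peq} and Lemma \ref{bulk}.

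Now take components in Lemma \ref{trans}(2). The entries of $Y^\pm$ are modes for the respective phases, so they are constant. The maps $Y^0_\pm$ join to a continuous function that is caloric off $\Sing$. It is caloric everywhere by \eqref{Cutoff}, and hence constant.

If the initial times converge to a finite $t_0$, the limiting initial interface is a hyperplane or the planar profile. It remains static. For the profile this is uniqueness. For the hyperplane it follows from Huisken's formula and the separation of the phases. The limiting linear fields are constant modes for $t\le t_0$, since $L_k=o(N_k)$. They are continuous in time and solve the equations for $t>t_0$. So they are ancient solutions, and the preceding argument applies.

The constant limits vanish, by the choice of frame. This proves \eqref{Claim}. If $t_0$ is finite, it also shows that $Z=o(N_k)$ locally at the initial time. Now \eqref{Zbound} on $Q_{2R}$ gives $\omega_k(0,1)\ls o(N_k)+N_kR^\gamma e^{-cR}$. Let $R\to\infty$.
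\end{proof}

\subsection{The regular-interface case}

\begin{prop}\label{regular}
There are $\eta_0>0$ and $C$ with the following property. Let $A$ be a $1$-flat solution on $\R^d\times[-4,0]$ with $\Theta\le2-\sigma$ at radii in $[\e,1]$. Suppose that $\Theta\le1+\eta_0$ at these radii for centers in $Q_1$, and that $\Phi(0,1)\le\eta_0$. Then
\[
\Phi(X,r)\le C\Phi(0,1)\,r^\beta\qquad\text{for }X\in Q_{1/2},\ \e\le r\le\tfrac12 .
\]
\end{prop}

\begin{proof}
Otherwise there are solutions, with $\eta_0\to0$, for which the supremum of
\[
\Phi(X,r)\big((1-|X|)/r\big)^\beta\qquad\text{over }X\in Q_1,\ \e\le r\le1-|X|
\]
is much larger than $\Phi(0,1)$. Almost maximizers $(X_k,r_k)$ satisfy $r_k/(1-|X_k|)\to0$. Dilate by $r_k$ about $X_k$. Lemma \ref{blowup}(1) applies with $N_k=4\Phi(X_k,r_k)$ and gives a contradiction.
\end{proof}

Near a regular point of a limiting flow, $\Theta$ is close to $1$ at some small fixed radius. By \eqref{Mono}, the approximating solutions then satisfy $\Theta\le1+\eta_0$ at all smaller radii. So Proposition \ref{regular} applies there, and the second condition in Lemma \ref{blowup}(2) is automatic.

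\subsection{The singular-interface case}

A subscript $T$ on $\Phi$, $\omega$ or $\osc$ denotes the supremum over all centers with $t\le T$.

\begin{prop}\label{singular}
There is $C$ with the following property. Let $\vr\le r_*$ and $\e\le\e_0(\vr)$. If the solution with data \eqref{Data} is $\vr$-flat up to time $T$, then
\[
N_T:=\sup_{\e\le r\le\vr}(\vr/r)^\alpha\,\Phi_T(r)\le C\big(\Phi_T(\vr)+L\vr\big).
\]
\end{prop}

\begin{proof}
Otherwise choose counterexamples with $C\to\infty$, and with $\e_k$ so small that \eqref{Density} holds. Almost maximizers $(X_k,r_k)$ satisfy $r_k/\vr_k\to0$. Put $N_k=2\Phi(X_k,r_k)$. Flatness gives $N_k\to0$. Moreover,
\[
\frac{Lr_k}{N_k}\ls\frac{L\vr_k}{N_T}\Big(\frac{r_k}{\vr_k}\Big)^{1-\alpha}\to0 .
\]
After dilation by $r_k$ about $X_k$, Lemma \ref{blowup}(2) gives a contradiction.
\end{proof}

\section{Constructions of weak solutions}\label{S5}

\subsection{General data: proof of Theorem \ref{main1}}

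\subsubsection{Propagation of flatness}

\begin{lem}\label{continue}
There are $\delta_*,\kappa,\vr_0>0$ with the following property. Let $\vr\le\vr_0$ and $\e\le\e_0(\vr)$. Suppose that $A$ is $\vr$-flat up to time $T$ and $\osc_T(4\vr)\le2\delta_*$. Then $A$ is $\vr$-flat up to time $T+\kappa\vr^2$, and as $\e\to0$,
\begin{equation}\label{Step}
N_{T+\kappa\vr^2}\le C\big(\osc_T(4\vr)+L\vr\big)+o(1).
\end{equation}
\end{lem}

\begin{proof}
Let $T'\le T+\kappa\vr^2$ be the last time up to which $A$ is $\vr$-flat. Consider a point $Y$. If $Q_{\sqrt{\e\vr}}(Y)$ contains some $Y'\in\cL$, then $A(Y)$ is within $o(1)$ of $\Sigma_{\lambda(Y')}$. Otherwise $A(Y)$ is within $o(1)$ of its polar factor, by Lemma \ref{bulk}. Hence
\begin{equation}\label{Top}
\omega_{T'}(\vr)+\Phi_{T'}(\vr)\ls\osc_{T'}(2\vr)+o(1).
\end{equation}
By Lemma \ref{mono}(3), each point of $\cS_\pm$ up to time $T'$ is within $C\sqrt\kappa\,\vr$ of a point of $\cS_\pm$ with time at most $T$. Thus
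\begin{equation}\label{Back}
\osc_{T'}(2\vr)\le\osc_T(4\vr)+C\kappa^{\alpha/2}N_{T'} .
\end{equation}
For small $\kappa$, these bounds and Proposition \ref{singular} give \eqref{Step} with $T'$ in place of $T+\kappa\vr^2$.

Let $\e\le r\le\vr/4$. If $Q_{2\sqrt{r\vr}}(X)$ meets $\cL$, then $\omega(X,r)\ls N_{T'}(r/\vr)^{\alpha/2}$. If it does not, Lemma \ref{bulk} gives $\omega(X,r)\ls\osc(X,r)+\e/\vr$. For $r\ge\vr/4$ use \eqref{Top} and \eqref{Back}. In all cases
\[
\omega_{T'}(r)\le C\big(\delta_*+L\vr_0+o(1)\big)(r/\vr)^{\alpha/2}.
\]
Choose $\delta_*$ and $\vr_0$ so that this is at most half the bound in \eqref{Flat}. Since $\omega_T(r)$ is continuous in $T$ and $r$, it follows that $T'=T+\kappa\vr^2$.
\end{proof}

To a sequence $\e\to0$ associate the supremum of those $T$ for which, for some $\vr$, all but finitely many $A_\e$ are $\vr$-flat up to time $T$. The data are $\vr$-flat for small $\vr$, so this supremum is positive by Lemma \ref{continue}. It can only increase when we pass to a subsequence. By a diagonal argument, choose a subsequence for which no further subsequence increases it, and call its value $T^*$.

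\subsubsection{Showing that the limit is a weak solution}

By Proposition \ref{Brakke} and \eqref{Density}, a further subsequence converges to an interface flow on $[0,T^*)$. By Proposition \ref{singular}, the maps $\pi_\pm(A_\e)$ on $\cS_\pm$ subconverge locally uniformly to $\alpha$-H\"older maps $A_\pm$ on $\Om_\pm\cup\Ga$. The convergence is uniform in space. Indeed, the layers stay in a bounded region, and far from them \eqref{Peq} is a linear system with bounded coefficients and constant initial values.

Since $\lambda(X)\in\Lambda$ on $\cL$, condition \eqref{Pair} holds on all of $\Ga$. The two alternatives in the proof of \eqref{Top} give the uniform convergence in Theorem \ref{main1}(2).

Lemma \ref{bulk} and \eqref{Peq} give \eqref{Flow} off $\Ga$. Proposition \ref{regular} and Lemma \ref{trans}(1) then give \eqref{Weak} for test functions vanishing near $\Sing$.

Near a singular point, $(A_+,A_-)$ is close to some $(P_+,P_-)\in\Lambda$. In the corresponding frame, $C_0=\frac12(P_++P_-)=\diag(I_{n-1},0)$. Every skew matrix $B$ satisfies $C_0:B^2\le-\frac12|B|^2$. So near this point,
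\[
C_0:(\na A_\pm A_\pm^\T\na A_\pm)\le-\tfrac14|\na A_\pm|^2 .
\]
Take the $C_0$ component of \eqref{Weak} with test function $\vp\chi$, where $\vp\ge0$ and $\chi$ is as in \eqref{Cutoff}. Integrate the linear gradient term by parts. All terms except the quadratic one are bounded independently of $\chi$. Hence $\na A_\pm$ is square integrable near the point. Since $\|\na\chi\|_{L^2}+\|\pa_t\chi\|_{L^1}\to0$, we may remove $\chi$ from \eqref{Weak}. Thus the limit is a weak solution.

\subsubsection{The continuation criterion}

Suppose that $T^*<\infty$ and that (3) fails for some $r$. Put $\vr=\min\{r/5,\vr_0\}$, decreased if necessary so that the data are $\vr$-flat. For each $T<T^*$, uniform convergence gives $\osc_T(4\vr)\le2\delta_*$ for small $\e$. Apply Lemma \ref{continue} finitely many times, starting from time zero. It shows that $A_\e$ is $\vr$-flat up to time $T+\kappa\vr^2$. For $T$ near $T^*$ this contradicts the definition of $T^*$. \qed

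\subsection{Global solutions: proof of Theorem \ref{main2}}

\subsubsection{Nearly constant fields}

Assume $L\le1$ and fix a small $\vr\le\vr_0$. Let $u(T)$ be the supremum of $|\pi_\pm(A_\e)-P_\pm|$ over $\cS_\pm\cap\{t\le T\}$ and both signs. As long as $u(T)\le\delta_*$, Lemmas \ref{continue} and \ref{mono}(3) give
\[
u(T+\kappa\vr^2)\le C\big(u(T)+L\big)+o(1).
\]
A fixed number of steps reaches time $T_e+1$. For small $\delta$ we conclude that $T^*>T_e+\frac12$, and that $|A_\pm-P_\pm|\le\min\{\delta_*/4,1\}$ up to this time.

After $T_e$ only one phase remains, say the minus phase. While $|A_--P_-|\le1$, equation \eqref{Flow} gives
\[
(\pa_t-\Delta)|A_--P_-|^2=-2\tr\big(\na A_-\na A_-^\T A_-P_-^\T\big)\le0 .
\]
So the bound persists, and Theorem \ref{main1}(3) gives $T^*=\infty$.

\subsubsection{The case $n=2$}

Suppose that $T^*<\infty$. The circles $\OO_\pm(2)$ span complementary planes, so \eqref{Weak} splits into two Neumann problems. We treat $A_+$ as a map into the unit circle, defined on $\cD=\Om_+\cup\Ga$. Extend everything to $t<0$ by its initial value. Blow-ups at radii tending to zero then subconverge to backgrounds of width zero.

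We first lift $A_+$. For a background, $\cD$ is connected by Lemma \ref{ancestor}. By compactness there is $K$ such that, for small $r$, any two points of $\cD$ at distance at most $2r$ are joined by a chain in $\cD$ with steps at most $r$. The chain stays within distance $Kr$ and uses no time later than both endpoints.

Fix $T<T^*$, and take $r$ so small that $A_+$ has small oscillation at scale $2Kr$. Suppose that a continuous angle $w$ is defined up to time $T'<T$, with $|w(X)-w(Y)|\le1$ for $|X-Y|\le r$. The chains show that $w$ has small oscillation at scale $2r$. Each point of $\cD$ up to time $T'+cr^2$ is within $r/2$ of a point of $\cD$ with time at most $T'$, as in Lemma \ref{mono}(3). So $w$ extends, with the same property, by choosing the nearest angle. Thus $A_+=e^{iw}$ on $[0,T^*)$.

By Lemma \ref{trans}(1), $|\na A_+|^2$ is locally square integrable near regular points. Regularity for the linear Neumann problem and the chain rule show that $w$ is caloric, with $\pa_\nu w=0$ at regular points.

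Let $N(T)$ be the $\alpha$-H\"older seminorm of $w$ up to time $T$, and let $u(T)=\sup_{t\le T}|w|$. Both are finite for $T<T^*$. We claim that
\[
N(T)\le C\big(u(T)+L\big)
\]
with $C$ independent of $T$. Otherwise almost extremal pairs have distances tending to zero. Blowing up about them gives a nonconstant mode with $[w]_\alpha<\infty$, contrary to Proposition \ref{Liouville}.

Comparing with earlier points as above, we get $u(T+\tau)\le u(T)+C\tau^{\alpha/2}N(T+\tau)$. For all $\tau$ below a fixed constant, this gives $u(T+\tau)\le2u(T)+L$. Hence $u$ and $N$ stay bounded as $T\to T^*$. The same holds for $A_-$, which contradicts Theorem \ref{main1}(3). \qed

\appendix
\section{Auxiliary geometric facts}

We use the following results on integral Brakke flows.
\begin{itemize}
\item Flows with locally bounded mass are compact. The support of a flow stays in the level set flow of its initial support \cite{I94}.
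\item If flows converge to a static hyperplane of multiplicity one, then in the interior they are eventually smooth and converge smoothly \cite{Br,KT,To14}.
\item The points at which no tangent flow has a spine of parabolic dimension greater than $j$ form a set of dimension at most $j$ \cite{W97}.
\end{itemize}

\subsection{Flows of density less than two}

\begin{lem}\label{structure}
Interface flows with $\Theta\le2-\sigma$ are compact, and $\Ga$ and $\Om_\pm\cup\Ga$ converge locally in Hausdorff distance. For any interface flow, $\Sing$ has dimension at most $d-2$ in the interior of the time interval, and $\Ga=\pa\Om_+=\pa\Om_-$.
\end{lem}

\begin{proof}
Since $\Theta\ge1$ on the support, the supports converge. So the splitting of the complement passes to the limit. Convergence is smooth near regular points of the limit, which is therefore an interface flow.

The same applies to tangent flows. Consider one whose spine has parabolic dimension at least $d-1$. If it is not static, it is a hyperplane that disappears at time zero. This is impossible, since the two phases would then be connected.

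If it is static, it is the product of a Euclidean space with a cone of dimension at most two. The link of a two-dimensional cone is a geodesic network. The density bound allows only triple junctions, and these are incompatible with two alternating phases. The same reasoning excludes singular one-dimensional cones. So the tangent flow is a static hyperplane of multiplicity one, and the point is regular.

Stratification gives the dimension bound. In particular regular points are dense in $\Ga$, which proves the last assertion.
\end{proof}

A compact part of $\Sing$ can thus be covered by dyadic parabolic cubes of sizes $r_i$, with $\sum r_i^{d-1}$ arbitrarily small. Multiplying cutoffs for these cubes gives a smooth $\chi$, with $0\le\chi\le1$, which vanishes near that part. It equals $1$ outside the doubled cubes $Q^i$, and
\begin{equation}\label{Cutoff}
|\pa_t\chi|+|\na\chi|^2+|\na^2\chi|\ls\sum_ir_i^{-2}1_{Q^i}.
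\end{equation}
The right side has arbitrarily small integral, both for Lebesgue measure and for $d\mu_t\,dt$.

We record one consequence; similar cutoff arguments appear in \cite{CCMS}. Let $\zeta\ge0$ be a bounded function on the regular set which is locally a nonincreasing function of time alone. Then $\zeta\mu_t$ satisfies Huisken's monotonicity formula, and its mass, if finite, does not increase. To see this, insert $\chi$ in the smooth computation. The extra terms are bounded by $C\iint(|\pa_t\chi|+(1+|\vec H|)|\na\chi|)\,d\mu_t\,dt$, which tends to zero.

For $Y\in\Om_+$, let $U(Y)$ be the open set of points that can be reached from $Y$ by a path in $\Om_+$ along which time strictly decreases.

\begin{lem}\label{ancestor}
There is $c_0=c_0(d,\sigma)>0$ with the following property. For any background of width zero and any $Y,Y'\in\Om_+$, there are arbitrarily large $r$ and points $Y''=(y'',-r^2)$ such that
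\[
|y''|\le r/c_0,\qquad Q_{c_0r}(Y'')\subset U(Y)\cap U(Y').
\]
\end{lem}

\begin{proof}
We may assume $\Ga\ne\emptyset$. Let $\zeta=1$ at those regular points near which the plus side lies in $U(Y)$, and $\zeta=0$ at the other regular points. Locally $\zeta$ is a nonincreasing function of time.

There are points of $\Om_-$ earlier than $Y$, and the segment from $Y$ to almost every such point misses $\Sing$. At its first point on $\Ga$ we have $\zeta=1$. Apply monotonicity to $\zeta\mu_t$ about that point, and then move the pole to the origin. The Gaussian mass of $\zeta\mu_{-r^2}$ is at least $1-o(1)$ as $r\to\infty$. The same holds for the function $\zeta'$ associated with $Y'$. The total Gaussian mass is at most $2-\sigma$. So for large $r$, the set $\{\zeta=\zeta'=1\}$ has Gaussian mass at least $\sigma/2$ at time $-r^2$.

By Lemma \ref{structure}, there is $c=c(d,\sigma)>0$ such that all but $\sigma/4$ of the Gaussian mass at that time lies in $B_{r/c}$, at points $X$ for which $\Ga\cap Q_{cr}(X)$ is a smooth, almost flat graph. Indeed, in any limit of rescaled backgrounds, the singular points at time $-1$ have zero $\HH^{d-1}$ measure. The upper density bounds control the mass near them, and elsewhere the convergence is smooth.

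Some such point $X$ has $\zeta=\zeta'=1$. The plus side of the graph contains the required cylinder.
\end{proof}

\subsection{Verification of condition {\rm(D)}}

\begin{lem}\label{examples}
Condition {\rm(D)} holds if $\Ga_0$ has entropy less than $2$. It also holds if the level set flow of $\Ga_0$ is the support of an integral Brakke flow $\bar\mu$ starting from $\Ga_0$, with Gaussian densities less than $2$ and $\dim\Sing\le d-2$.
\end{lem}

\begin{proof}
The entropy is the supremum of the Gaussian integrals over $\Ga_0$. So the first statement follows from Huisken's formula.

For the second, any flow $\mu$ in (D) is supported in the support of $\bar\mu$. By the constancy theorem and Brakke's inequality, $\mu_t=\theta\bar\mu_t$ for almost every $t$. Here $\theta$ is a bounded integer which, on the regular set, is locally a nonincreasing function of time. It is at most $1$ for small $t$. The mass of $(\theta-1)_+\bar\mu_t$ does not increase, by the consequence of \eqref{Cutoff} recorded above. Hence $\theta\le1$, and the densities of $\mu$ are at most those of $\bar\mu$.
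\end{proof}

The second hypothesis is satisfied when the level set flow is a Brakke flow whose singularities are all spheres or cylinders of multiplicity one. This is the case for boundaries of mean convex domains, by White \cite{W00,W03,W15}. It is also the case for generic closed embedded surfaces in $\R^3$, by \cite{BK,CCMS,CCS}.

\end{document}
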